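\documentclass[a4paper,reqno,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\ls}{\lesssim}
\newcommand{\HS}{{\rm HS}}
\newcommand{\lo}{{\rm lo}}
\newcommand{\hi}{{\rm hi}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\BigO}{\mathcal{O}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\FL}{\mathcal F L}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
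\numberwithin{equation}{section}

\begin{document}

\subjclass{35Q55, 35Q53, 37K10, 34L40, 60G30}
\keywords{Dirac operator, distributional potential, invariant measure,
quasi-invariance, cubic NLS, KdV}


\title[Invariant measures for the periodic NLS and KdV]
{Invariant measures of all subcritical regularities for the periodic cubic NLS and KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evolve Gaussian Fourier series with coefficients of size $|n|^{-\alpha}$ by the
Wick-ordered cubic Schr\"odinger equation, focusing or defocusing, and by the
Korteweg--de Vries equation on the circle. For every $\alpha>0$ in the first case and
every $\alpha>-1/2$ in the second, we construct an invariant probability measure that is
equivalent to the law of the series. This law is therefore quasi-invariant, with bounds
uniform in time. The proof rests on Hilbert--Schmidt estimates for Lax operators with
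distributional potentials.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$ carry the normalized Lebesgue measure. For
$q=\sum_n \wh q(n)e^{\ii nx}$, put $M(q)=\sum_n|\wh q(n)|^2$. We consider the
Wick-ordered cubic Schr\"odinger equation
\begin{equation}\label{NLS}\tag{NLS}
\ii q_t=-q_{xx}+2\sigma\big(|q|^2-2M(q)\big)q,\qquad \sigma\in\{1,-1\},
\end{equation}
and, for real $q$ with zero mean, the Korteweg--de Vries equation
\begin{equation}\label{KdV}\tag{KdV}
q_t=-q_{xxx}+6qq_x .
\end{equation}
In $L^2$, the solutions of \eqref{NLS} are those of the usual cubic equation multiplied
by $e^{4\ii\sigma M(q)t}$. Outside $L^2$ the renormalization is necessary, see
\cite{GO}. For both equations, the flow on smooth data extends to a jointly continuous
group $\Phi:\R\times\cX\to\cX$. Here
\begin{equation}\label{X.def}
\begin{aligned}
\cX&=\FL^p=\{q \,:\, \wh q\in\ell^p(\Z)\},\quad 2\le p<\infty, &&\text{for \eqref{NLS}},\\
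\cX&=\{q\in H^{-\gamma}(\T;\R)\,:\,\wh q(0)=0\},\quad 0\le\gamma\le1, &&\text{for \eqref{KdV}},
\end{aligned}
\end{equation}
see \cite{GH,OW} and \cite{KT}, respectively.

Let $g_n$ be complex Gaussian variables with $\E g_n=\E g_n^2=0$ and $\E|g_n|^2=1$.
For \eqref{NLS} they are independent and $n\in\Z$. For \eqref{KdV} they are independent
for $n>0$, $g_{-n}=\ov{g_n}$, and $n=0$ is omitted from all Fourier series. Given a
positive weight $f$, even in the case of \eqref{KdV}, we denote by $\mu[f]$ the law of
\begin{equation}\label{series}
\sum_n f(n)^{-\frac12}g_ne^{\ii nx}.
\end{equation}
We study $\mu=\mu[\omega]$, where for some $\alpha\in\R$ and $c>0$
\begin{equation}\label{omega.cond}
\sum_{n\ne0}\big(|n|^{-2\alpha}\omega(n)-c\big)^2<\infty .
\end{equation}
The model case is $\omega(n)=\langle n\rangle^{2\alpha}=(1+n^2)^\alpha$. The samples of
$\mu$ belong to $H^s$ exactly for $s<\alpha-1/2$. If $\alpha\le1/2$, they are almost
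surely neither integrable functions nor measures, by the Paley--Zygmund theorem
\cite{Kahane}.

Two questions about $\mu$ have received much attention. Is $\mu$ \emph{quasi-invariant},
i.e., does every $\Phi_t$ preserve its null sets? And, more strongly, is $\mu$ equivalent
to an invariant measure? We answer both affirmatively for all $\alpha$ such that $\mu$ is
carried by a space in \eqref{X.def}, see Theorem~\ref{thm:main}.

Invariant measures with a density with respect to $\mu$ are classical for integer
$\alpha$: see \cite{Bourgain} for $\alpha=1$, \cite{Zh1,Zh2} for larger integers, and
\cite{QV} for \eqref{KdV} with $\alpha=0$. The work closest to ours is that of Chapouto
and Forlano \cite{CF}. From the conservation laws of Killip, Vi\c{s}an and Zhang
\cite{KVZ} they built invariant weighted Gaussian measures for the defocusing mKdV and
cubic Schr\"odinger equations with $1/2<\alpha<1$. Through the Miura map they also
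obtained invariant measures for \eqref{KdV} that are rougher than white noise.
The study of quasi-invariance for dispersive equations was started in \cite{Tz}. For the
cubic Schr\"odinger equation it was carried on in \cite{PTV,FTr}, and Forlano and Seong
\cite{FS} reached $\alpha>1/2$, the whole range in which the samples lie in $L^2$. For
$\alpha\le1/2$, the quasi-invariance results known to us require stronger dispersion
\cite{OS,FT}. To our knowledge, both questions were open for \eqref{NLS} with
$0<\alpha\le1/2$, and the second one was open for both equations for all non-integer
$\alpha>1$.

Our starting point is the method of Mityagin and Siegl \cite{MS} for Dirac operators
whose potential $V$ has power-decaying Fourier coefficients. They place $V$ between two
square roots $K$ of the free resolvent and sum the matrix elements of $B=KVK$ along
diagonals. This shows that $B$ is Hilbert--Schmidt, and small for a large spectral
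parameter, however slow the power decay is. The same operator underlies the conservation
laws in \cite{KVZ}, which are series in $\tr B^k$. We use the Hilbert--Schmidt bound in
two ways. Applied to the whole potential, it makes $B$ small along entire orbits. Applied
to the high frequencies, it controls two factors in $\tr B^k$ by a Gaussian quadratic
form that matches the covariance of $\mu$. The other factors are estimated in the
operator norm, which is much smaller for random potentials. This gain is what allows us
to pass below $L^2$.

Conserved quantities of fractional order are obtained by integrating in the spectral
parameter, as in \cite{KVZ,KoT,CF}. To prove invariance, we let the temperature of the
Gibbs measure tend to infinity, an idea used for white noise in \cite{OQV}. Thus the only
invariance result that we need is the following one. Set
\begin{equation}\label{d.def}
d=1,\quad P(q)=\sigma\int_\T|q|^4\quad\text{for \eqref{NLS}};\qquad
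d=2,\quad P(q)=2\int_\T q^3\quad\text{for \eqref{KdV}}.
\end{equation}
The number $d$ is the order of the Lax operator, the energy is $M(q_x)+P(q)$, and
$\mu[f]$ has the formal density $\exp(-\frac1d\sum_n f(n)|\wh q(n)|^2)$.

\begin{theorem}[Bourgain \cite{Bourgain}]\label{thm:Gibbs}
For all $\tau,\Lambda>0$, the Gibbs measure
\begin{equation}\label{Gibbs}
\one_{\{M\le\Lambda\}}\,e^{-\tau P/d}\,\dd\mu[1+\tau n^2]
\end{equation}
is a finite measure on $L^2$ that is invariant under the flow.
\end{theorem}

In \cite{Bourgain} the Schr\"odinger equation is not renormalized. This makes no
difference, since \eqref{Gibbs} is invariant under $q\mapsto e^{\ii\vartheta}q$, and hence
also under rotations by an angle that depends on $M(q)$.

\begin{theorem}\label{thm:main}
Consider either \eqref{NLS} with $\sigma=\pm1$ and $\alpha>0$, or \eqref{KdV} with
$\alpha>-1/2$. Let $\mu=\mu[\omega]$ with $\omega$ as in \eqref{omega.cond}, and let
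$\cX$ be as in \eqref{X.def} with $p$ large enough, respectively with $\gamma<1$ close
enough to $1$. Then $\mu(\cX)=1$ and
\begin{enumerate}[\upshape (i)]
\item there is a probability measure $\nu$, equivalent to $\mu$, such that
$(\Phi_t)_*\nu=\nu$ for all $t\in\R$;
\item $(\Phi_t)_*\mu$ is equivalent to $\mu$ for all $t\in\R$;
\item $\cX$ is a union of open invariant s�ts $U_j$, $j\in\N$, such that for every
$\eta\in(0,1)$
\begin{equation}\label{quant}
\mu(\Phi_tS)\le C_{j,\eta}\,\mu(S)^{1-\eta}
\quad\text{for all } t\in\R \text{ and all Borel sets } S\subset U_j .
\end{equation}
\end{enumerate}
\end{theorem}

For $\alpha>1/2$ the invariant measures in the proof are carried by $L^2$ and are
rotation invariant, so the conclusions hold for the usual cubic Schr\"odinger equation as
well. By (i) and the Poincar\'e theorem, $\mu$-almost every solution is recurrent. By
(ii), for $\alpha\le1/2$ and any fixed $t$, the distribution $\Phi_tq$ is almost surely
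not a measure. By (iii), Fernique's theorem and the Borel--Cantelli lemma, for
$s<\alpha-1/2$ and any sequence of times $t_k$ we have
$\|\Phi_{t_k}q\|_{B^s_{\infty,\infty}}=\BigO(\sqrt{\log k})$ almost surely.

The conditions on $\alpha$ say precisely that $\mu(H^{-1/2})=1$ for \eqref{NLS} and
$\mu(H^{-1})=1$ for \eqref{KdV}. Below these spaces the equations are ill-posed
\cite{OW2,Mol}. We do not treat the endpoint $\alpha=0$ for \eqref{NLS}; solutions with
white noise data are the subject of the recent preprint \cite{WN}.

\section{Proof of Theorem~\ref{thm:main}}

We treat the two equations together. For $\kappa\ge1$, let
\begin{equation}
\begin{aligned}
A&=\begin{pmatrix}\kappa-\partial_x&0\\0&\kappa+\partial_x\end{pmatrix},
& V&=\begin{pmatrix}0&q\\-\sigma\ov q&0\end{pmatrix}
&&\text{in } L^2(\T)\oplus L^2(\T) &&\text{for \eqref{NLS}},\\
A&=\kappa^2-\partial_x^2, & V&=q &&\text{in } L^2(\T) &&\text{for \eqref{KdV}}.
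\end{aligned}
\end{equation}
Put $K=A^{-1/2}$, with the principal branch of the root, and define
\begin{equation}
B\equiv B(\kappa;q)=KVK
\end{equation}
by its matrix in the Fourier basis.

We fix the parameters
\begin{equation}\label{beta.def}
\beta=\begin{cases}\alpha,&\alpha\le0,\\ \alpha/(2+4\alpha),&\alpha>0,\end{cases}
\qquad\text{so that}\qquad \frac{1-d}2<\beta\le\min\Big\{\alpha,\frac14\Big\}.
\end{equation}
For \eqref{NLS} take any $p>1/\beta$ and then $\gamma\in(\frac12-\frac1p,\frac12)$. For
\eqref{KdV} take any $\gamma\in(\frac12-\beta,1)$. In both cases $0<\gamma<d/2$, and
$\cX$ is continuously embedded in $H^{-\gamma}$. Finally, let
\begin{equation}\label{delta.def}
\rho=d-\frac12-\gamma>0,\qquad
\delta=\frac13\min\Big\{\rho,\frac{d-1+2\beta}{d}\Big\}\in\Big(0,\frac13\Big).
\end{equation}

\subsection{Estimates of $B$}

We use the notation
\[
w(x)=\frac{\log(2+|x|)}{(1+|x|)^d},\qquad
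\|q\|_\kappa^2=\sum_n\frac{|\wh q(n)|^2}{(\kappa^2+n^2)^{\gamma}} .
\]
For $J\in\{\kappa,2\kappa,4\kappa,\dots\}$, let $q^{(J)}$ be the part of $q$ with
frequencies $|n|\le\kappa$ if $J=\kappa$, and with $J/2<|n|\le J$ otherwise. The first
claim below is the diagonal summation of \cite{MS,KVZ}.

\begin{lemma}\label{lem:B}
For $\kappa\ge1$ and $q\in H^{-\gamma}$,
\begin{align}
\|B(\kappa;q)\|_\HS^2&\ls\kappa^{1-2d}\sum_nw(n/\kappa)|\wh q(n)|^2
\ls\kappa^{-2\rho}\|q\|_\kappa^2,\label{B.HS}\\
\|B(\kappa;q)\|&\ls\kappa^{-\frac d2}\sum_JJ^{-\frac d2}\|q^{(J)}\|_{L^\infty}.\label{B.op}
\end{align}
\end{lemma}

\begin{proof}
The symbol of $K$ has modulus comparable to $(\kappa+|\xi|)^{-d/2}$, and the matrix of
$V$ is constant along diagonals. Therefore
\[
\|B\|_\HS^2\ls\sum_n|\wh q(n)|^2\sum_{\xi\in\Z}
\frac1{(\kappa+|\xi|)^d(\kappa+|\xi+n|)^d}.
\]
In the inner sum we may assume by symmetry that $|\xi|\le|\xi+n|$, so that
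$|\xi+n|\ge|n|/2$. The terms with $|\xi|\le2|n|$ contribute at most
$C(\kappa+|n|)^{-d}\kappa^{1-d}\log(2+|n|/\kappa)$, and the others at most
$C(\kappa+|n|)^{1-2d}$. Both bounds are $\ls\kappa^{1-2d}w(n/\kappa)$. Since $2\gamma<d$,
we have $w(x)\ls(1+x^2)^{-\gamma}$, and \eqref{B.HS} follows.

The term $J=\kappa$ in \eqref{B.op} comes from $\|K\|\le\kappa^{-d/2}$. For $J>\kappa$,
let $V_J$ be the potential built from $q^{(J)}$ and let $\Pi$ be the projection onto the
frequencies $|\xi|>J/4$. Then $V_J=\Pi V_J+(I-\Pi)V_J\Pi$ and $\|K\Pi\|\ls J^{-d/2}$, so
$\|KV_JK\|\ls(\kappa J)^{-d/2}\|q^{(J)}\|_{L^\infty}$.
\end{proof}

\subsection{Conserved quantities}

Let $c_0=-\sigma/\pi$ for \eqref{NLS} and $c_0=4/\pi$ for \eqref{KdV}. If $\|B\|_\HS<1$,
we define
\begin{equation}\label{D.def}
D(\kappa;q)=c_0\,\kappa^{2d-1}\tanh(\pi\kappa)\,
\Re\sum_{k=2}^\infty\frac{(-1)^k}k\tr B(\kappa;q)^k .
\end{equation}
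Up to the prefactor, this is the logarithm of the modulus of the regularized determinant
of $I+B$. We use the following result of \cite[Sections 2 and 4]{KVZ}: there is
$c_*\in(0,1/2]$ such that $D(\kappa;q(t))$ is constant along every smooth solution as long
as $\|B(\kappa;q(t))\|_\HS\le c_*$. For \eqref{NLS}, $D$ is invariant under phase
rotations, so the renormalization plays no role here.

By partial fractions,
\[
\sum_{\xi\in\Z}\frac1{(\kappa+\ii\xi)(\kappa-\ii(\xi+n))}
=\frac{2\pi\coth(\pi\kappa)}{2\kappa-\ii n},\qquad
\sum_{\xi\in\Z}\frac1{(\kappa^2+\xi^2)(\kappa^2+(\xi+n)^2)}
=\frac{2\pi\coth(\pi\kappa)}{\kappa(4\kappa^2+n^2)},
\]
where $n\ne0$ in the second formula. Hence for both equations the term $k=2$ in
\eqref{D.def} is
\begin{equation}\label{D2}
D_2(\kappa;q)=\sum_n\frac{4\kappa^2}{4\kappa^2+n^2}|\wh q(n)|^2 .
\end{equation}

We first construct a conserved cut-off. For $\kappa_0\in\N$ and $\eps>0$, let
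\begin{equation}
\Omega=\{q\in\cX\,:\,\kappa_0^{-\rho}\|q\|_{\kappa_0}<\eps\}.
\end{equation}

\begin{lemma}\label{lem:chi}
There is $\eps>0$, independent of $\kappa_0$, such that
\begin{equation}\label{B.small}
\|B(\kappa;q)\|_\HS\le c_*(\kappa_0/\kappa)^\rho,\qquad q\in\Omega,\ \kappa\ge\kappa_0,
\end{equation}
and there is a continuous function $\chi:\cX\to[0,1]$, supported in $\Omega$, with the
following properties.
\begin{enumerate}[\upshape (i)]
\item $\chi\circ\Phi_t=\chi$ for all $t\in\R$.
\item If $\chi(q)>0$ and $\kappa\ge\kappa_0$, then $D(\kappa;\Phi_tq)=D(\kappa;q)$ for all
$t\in\R$.
\item For every $q\in\cX$, we have $\chi(q)>0$ once $\kappa_0$ is large enough.
\end{enumerate}
\end{lemma}

\begin{proof}
The norm $\|q\|_\kappa$ decreases in $\kappa$, so \eqref{B.HS} gives \eqref{B.small} for
small $\eps$. It also gives, for $q\in\Omega$ and $\kappa\ge\kappa_0$,
\begin{equation}\label{D.D2}
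|D(\kappa;q)-D_2(\kappa;q)|\ls\kappa^{2d-1}\|B\|_\HS^3
\ls\eps\,\kappa^{2\gamma}(\kappa_0/\kappa)^\rho\|q\|_{\kappa_0}^2 .
\end{equation}
Consider the continuous function
\[
\cN(q)=\int_{\kappa_0}^\infty D(\kappa;q)\,\kappa^{-2\gamma-1}\,\dd\kappa,\qquad q\in\Omega .
\]
Since $0<\gamma<1$, the contribution of $D_2$ is comparable to $\|q\|_{\kappa_0}^2$. By
\eqref{D.D2}, the rest is $\BigO(\eps\|q\|_{\kappa_0}^2)$. Thus for small $\eps$ we have
$C_0^{-1}\|q\|_{\kappa_0}^2\le\cN(q)\le C_0\|q\|_{\kappa_0}^2$ on $\Omega$, with $C_0$
independent of $\kappa_0$. Define
\[
\chi=\big(1-4C_0\eps^{-2}\kappa_0^{-2\rho}\cN\big)_+\ \text{ on }\Omega,\qquad
\chi=0\ \text{ on }\cX\setminus\Omega .
\]
Then $\chi(q)=0$ whenever $\kappa_0^{-\rho}\|q\|_{\kappa_0}\ge\eps/2$, so $\chi$ is
continuous. Claim (iii) holds because $\kappa_0^{-\rho}\|q\|_{\kappa_0}\to0$ as
$\kappa_0\to\infty$.

Let $q$ be smooth with $\chi(q)>0$. While $\Phi_tq\in\Omega$, all $D(\kappa;\Phi_tq)$ with
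$\kappa\ge\kappa_0$ are constant, and so is $\chi(\Phi_tq)$. In particular,
$\kappa_0^{-\rho}\|\Phi_tq\|_{\kappa_0}<\eps/2$ for these $t$, and the orbit never leaves
$\Omega$. Together with the group property, this proves (i) and (ii) for smooth $q$. The
general case follows by density.
\end{proof}

From now on $\kappa_0$ is fixed. Implicit constants may depend on $\kappa_0$ and on the
other fixed parameters, but not on $\kappa$, $q$, or the parameter $N$ introduced below.

Choose successively $\theta\in(0,1)$ and integers $k_0\ge4$ and $m\ge k_0$ such that
\begin{equation}\label{param}
2|\alpha|(1-\theta)\le\delta,\qquad \rho k_0\ge2d+2|\alpha|,\qquad
2m(1-\theta)\ge2d+2|\alpha|+1 .
\end{equation}
In particular, $m>\alpha$. Define $\phi$ and the coefficients $a_j$ by
\begin{equation}\label{phi.def}
\phi(x)=\prod_{j=1}^m\frac{x^2}{x^2+4j^2}=1+\sum_{j=1}^ma_j\frac{4j^2}{x^2+4j^2}.
\end{equation}
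Since $\phi(x)=\BigO(x^{2m})$ at the origin,
\begin{equation}\label{moments}
\sum_{j=1}^ma_jj^{-2l}=0,\qquad 1\le l\le m-1 .
\end{equation}
For $\kappa\ge\kappa_0$, put
\begin{equation}
\cR(\kappa;q)=\sum_{j=1}^ma_j\big(D(j\kappa;q)-D_2(j\kappa;q)\big),\qquad q\in\Omega,
\end{equation}
and $\cR(\kappa;q)=0$ for $q\notin\Omega$. By \eqref{D2} and \eqref{phi.def}, for
$q\in\Omega\cap L^2$
\begin{equation}\label{cons.comb}
M(q)+\sum_{j=1}^ma_jD(j\kappa;q)=\sum_n\phi(n/\kappa)|\wh q(n)|^2+\cR(\kappa;q).
\end{equation}

The next lemma shows that, thanks to \eqref{moments}, only terms with two high
frequencies matter in $\cR$. Let $L=\kappa^\theta$ and write $q=q^\lo+q^\hi$, where
$q^\lo$ contains the frequencies $|n|\le L$. Set
\begin{equation}\label{XZ.def}
X=\|B(\kappa;q^\lo)\|+\|B(\kappa;q^\hi)\|,\qquad
Z=\kappa^{2\alpha}\sum_{|n|>L}w(n/\kappa)|\wh q(n)|^2 .
\end{equation}

\begin{lemma}\label{lem:R}
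For $q\in\Omega$ and $\kappa\ge\kappa_0$, we have $X\ls\kappa^{-\rho}$ and
\begin{equation}\label{R.est}
\kappa^{2\alpha}|\cR(\kappa;q)|\ls\kappa^{-1}+X^{\frac2d}Z .
\end{equation}
\end{lemma}

\begin{proof}
The bound on $X$ follows from \eqref{B.HS}. By continuity, it suffices to prove
\eqref{R.est} for smooth $q$. By \eqref{B.small} and \eqref{param}, the terms of
\eqref{D.def} with $k>k_0$ contribute to the left side of \eqref{R.est} at most
$C\kappa^{2\alpha+2d-1-\rho k_0}\le C\kappa^{-1}$. For \eqref{NLS} the traces with odd
$k$ vanish. So it remains to consider $2+2/d\le k\le k_0$, with $k$ even for \eqref{NLS}.

Expand $\tr B(j\kappa;q^\lo+q^\hi)^k$ into $2^k$ terms. In a term with at least two
factors $B(j\kappa;q^\hi)$, we estimate two of them in the Hilbert--Schmidt norm and all
the remaining factors in the operator norm. The operator $K(j\kappa)K(\kappa)^{-1}$ is a
contraction commuting with $K$, so these norms are at most the corresponding ones at
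$\kappa$. By \eqref{B.HS}, the contribution of such a term is at most
\[
C\kappa^{2\alpha+2d-1}X^{k-2}\|B(\kappa;q^\hi)\|_\HS^2\ls X^{k-2}Z\ls X^{\frac2d}Z .
\]

For the terms with at most one high factor, we compute in the Fourier basis:
\begin{equation}\label{tr.formula}
\Re\tr B(\kappa;q)^k=C_k\sum_{n_1+\dots+n_k=0}\wh{q_1}(n_1)\cdots\wh{q_k}(n_k)
\sum_{\xi\in\Z}h_k(\kappa;\xi+\zeta_1,\dots,\xi+\zeta_k),
\end{equation}
where $\zeta_l=n_1+\dots+n_l$. For \eqref{KdV}, we have $C_k=1$, $q_l=q$ and
\[
h_k(\kappa;x)=\prod_{l=1}^k(\kappa^2+x_l^2)^{-1}.
\]
For \eqref{NLS}, we have $C_k=2(-\sigma)^{k/2}$, the $q_l$ are alternately $\ov q$ and
$q$, and
\[
h_k(\kappa;x)=\Re\prod_{l=1}^k\big(\kappa+(-1)^l\,\ii x_l\big)^{-1}.
\]
The real part can be put on the symbol because, with $G_\pm=(\kappa\pm\partial_x)^{-1}$,
the complex conjugate of $\tr(G_-qG_+\ov q)^{k/2}$ is $\tr(G_+qG_-\ov q)^{k/2}$. In both
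cases $h_k$ is even in $x$ and homogeneous of degree $-dk$ in $(\kappa,x)$.

Apply \eqref{tr.formula} to $q^\lo+sq^\hi$, $s\in\R$, and compare the coefficients of
$s^0$ and $s^1$. We see that the terms in question form the part of the sum in which at
most one $|n_l|$ exceeds $L$. As $n_1+\dots+n_k=0$, in this part $|n_l|\le kL$ for all
$l$, and so $|\zeta|\ls L$.

As a function of $\xi$, the symbol in \eqref{tr.formula} extends holomorphically to
$|\Im\xi|\le\kappa/2$. By H\"older's inequality, its $L^1$-norms on horizontal lines in
this strip are bounded uniformly in $\kappa$ and $\zeta$. Hence the Poisson summation
formula and homogeneity yield
\begin{equation}\label{Poisson}
\kappa^{2d-1}\tanh(\pi\kappa)\sum_{\xi\in\Z}h_k(\kappa;\xi+\zeta_1,\dots,\xi+\zeta_k)
=\kappa^{-r}H_k(\zeta/\kappa)+\BigO(e^{-\kappa}),
\end{equation}
where $r=dk-2d$ and $H_k(z)=\int_\R h_k(1;\xi+z_1,\dots,\xi+z_k)\,\dd\xi$. The number $r$
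is even, $2\le r\le2m$, and the function $H_k$ is smooth, bounded and even. Thus, by
Taylor's formula, for $|\zeta|\ls L$
\[
\kappa^{-r}H_k(\zeta/\kappa)=\sum_{r\le2l<2m}p_l(\zeta)\kappa^{-2l}
+\BigO\big(L^{-r}(L/\kappa)^{2m}\big),
\]
with polynomials $p_l$ that do not depend on $\kappa$. Now replace $\kappa$ by $j\kappa$,
keeping $L$ fixed, multiply by $a_j$ and sum over $j$. All the terms with $p_l$ cancel by
\eqref{moments}. Finally, for $q\in\Omega$ the Cauchy--Schwarz inequality gives
$\sum_{|n|\le kL}|\wh q(n)|\ls L^{1/2+\gamma}\le L^d$. Therefore the terms with at most
one high factor contribute at most
\[
C\kappa^{2\alpha}L^{dk}\big(L^{-r}(L/\kappa)^{2m}+e^{-\kappa}\big)
\ls\kappa^{2|\alpha|+2d-2m(1-\theta)}+\kappa^{-1}\ls\kappa^{-1},
\]
where we used \eqref{param} in the last step.
\end{proof}

\subsection{Gaussian estimates}

The function $\phi$ increases from $0$ to $1$ on $[0,\infty)$, so it is the distribution
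function of a positive random variable $Y$. The density of $Y$ is $\BigO(y^{2m-1})$ at the
origin and $\BigO(y^{-3})$ at infinity. As $-1<\alpha<m$, the number
$b=c/\E Y^{-2\alpha}$ is positive and finite; here $c$ is the constant in
\eqref{omega.cond}. For $\kappa_0\le N\le\infty$, define
\begin{equation}\label{f.def}
u_N(n)=\kappa_0^{2\alpha}+2\alpha\int_{\kappa_0}^N\phi(n/\kappa)\kappa^{2\alpha-1}\,\dd\kappa,
\qquad f_N(n)=b\,u_N(n)+N^{-4}n^2,
\end{equation}
where the last term is absent for $N=\infty$.

\begin{lemma}\label{lem:f}
We have $f_N(n)\to f_\infty(n)$ as $N\to\infty$ for every $n$, and
\begin{align}
f_N(n)&\gtrsim\min\{\langle n\rangle,N\}^{2\alpha}+N^{-4}n^2\gtrsim\langle n\rangle^{2\beta},
\label{f.low}\\
f_\infty(n)&=c|n|^{2\alpha}+\BigO(n^{-2}),\qquad |n|\to\infty.\label{f.asym}
\end{align}
\end{lemma}

\begin{proof}
The convergence is clear from \eqref{f.def}. Since $\phi(n/\kappa)$ is the probability
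that $\kappa\le|n|/Y$, Fubini's theorem gives
\[
u_N(n)=\E\Big[\min\big\{\max\{\kappa_0,|n|/Y\},N\big\}^{2\alpha}\Big].
\]
Restricting the expectation to the event $1\le Y\le2$ proves the first inequality in
\eqref{f.low}. The second one is immediate if $\alpha\le0$ or $|n|\le N$. Otherwise it
follows from \eqref{beta.def} and
\[
N^{2\alpha}+N^{-4}n^2\ge(N^{2\alpha})^{\frac2{2+\alpha}}(N^{-4}n^2)^{\frac\alpha{2+\alpha}}
=|n|^{\frac{2\alpha}{2+\alpha}} .
\]
Finally, \eqref{f.asym} holds because
\[
\big|u_\infty(n)-|n|^{2\alpha}\E Y^{-2\alpha}\big|
\le\E\Big[\big(\kappa_0^{2\alpha}+(|n|/Y)^{2\alpha}\big)\one_{\{Y>|n|/\kappa_0\}}\Big]
\ls n^{-2}.\qedhere
\]
\end{proof}

Let $q_N$ be the series \eqref{series} with $f=f_N$, built from the same $g_n$ for all
$N$. By \eqref{f.low} and the choice of $p$ and $\gamma$, dominated convergence shows that
$q_N\in\cX$ almost surely and
\begin{equation}\label{qN.conv}
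q_N\to q_\infty\ \text{ in $\cX$, in probability, as } N\to\infty.
\end{equation}

For $s=1,2$, we use the Orlicz norms
$\|F\|_{\psi_s}=\inf\{\lambda>0:\E\exp(|F/\lambda|^s)\le2\}$. Note that
$\||F|^{2/d}\|_{\psi_1}\ls\|F\|_{\psi_2}^{2/d}$. The supremum of a trigonometric
polynomial of degree at most $J$ is comparable to its maximum over $\BigO(J)$ equally
spaced points. A union bound therefore gives the Salem--Zygmund estimate
\begin{equation}\label{SZ}
\bigg\|\,\Big\|\sum_{|n|\le J}v_ng_ne^{\ii nx}\Big\|_{L^\infty}\bigg\|_{\psi_2}
\ls\Big(\log(2+J)\sum_{|n|\le J}|v_n|^2\Big)^{\frac12}
\end{equation}
for any deterministic coefficients $v_n$.

\begin{lemma}\label{lem:psi1}
For finite $\kappa$ with $\kappa_0\le\kappa\le N\le\infty$,
\begin{equation}
\big\|\kappa^{2\alpha}\cR(\kappa;q_N)\big\|_{\psi_1}\ls\kappa^{-\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ and $Z$ be as in \eqref{XZ.def} with $q=q_N$. By \eqref{f.low},
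$\sum_{|n|\le J}f_N(n)^{-1}\ls J^{1-2\beta}$. We apply \eqref{B.op} and \eqref{SZ} to
$q^\lo$ and $q^\hi$. Since $\beta>(1-d)/2$, we obtain
\[
\|X\|_{\psi_2}\ls\kappa^{-\frac d2}\sum_JJ^{\frac{1-d}2-\beta}\sqrt{\log(2+J)}
\ls\kappa^{\frac12-d-\beta}\sqrt{\log(2+\kappa)} .
\]
By \eqref{delta.def}, this implies
\begin{equation}\label{X.psi}
\|X^{\frac2d}\|_{\psi_1}\ls\kappa^{-1-\frac{d-1+2\beta}d}\log(2+\kappa)\ls\kappa^{-1-2\delta}.
\end{equation}

Next, $Z=\sum_{|n|>L}z_n|g_n|^2$ with $z_n=\kappa^{2\alpha}w(n/\kappa)/f_N(n)$. We claim
that
\begin{equation}\label{z.est}
z_*:=\sup_{|n|>L}z_n\ls\kappa^\delta,\qquad \E Z=\sum_{|n|>L}z_n\ls\kappa^{1+\delta}.
\end{equation}
If $\alpha\le0$, then $d=2$ and $z_n\ls(|n|/\kappa)^{2|\alpha|}w(n/\kappa)$ with
$2|\alpha|<1$, so \eqref{z.est} is clear. Let $\alpha>0$. For $L<|n|\le\kappa$, by
\eqref{f.low} and \eqref{param}, $z_n\ls(\kappa/L)^{2\alpha}\le\kappa^\delta$. For
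$|n|>\kappa$, both bounds in \eqref{f.low} and the assumption $\kappa\le N$ give
\[
z_n\ls w(n/\kappa)\min\{1,\kappa^{2\alpha}|n|^{-2\beta}\}.
\]
These terms are bounded. Splitting their sum at $|n|=\kappa^{\alpha/\beta}$, we see that
it is $\ls\kappa\log^2(2+\kappa)$. This proves \eqref{z.est}.

The variable $Z$ is a sum of independent standard exponential variables with coefficients
at most $2z_*$. Since $-\log(1-s)\le2s$ for $0\le s\le1/2$, we have
$\E e^{Z/(4z_*)}\le e^{\E Z/(2z_*)}$, and so
\begin{equation}\label{Z.psi}
\|(Z-2\E Z)_+\|_{\psi_1}\le4z_* .
\end{equation}
On the event $q_N\in\Omega$, Lemma~\ref{lem:R} gives the deterministic bound
$X^{2/d}\ls\kappa^{-\rho}\le\kappa^{-3\delta}$, and therefore
\[
\kappa^{2\alpha}|\cR(\kappa;q_N)|\ls\kappa^{-1}+X^{\frac2d}\,\E Z+\kappa^{-3\delta}(Z-2\E Z)_+ .
\]
Outside this event the left side vanishes. The claim now follows from \eqref{X.psi},
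\eqref{z.est} and \eqref{Z.psi}.
\end{proof}

Define
\begin{equation}\label{RN.def}
R_N(q)=2\alpha b\int_{\kappa_0}^N\cR(\kappa;q)\kappa^{2\alpha-1}\,\dd\kappa .
\end{equation}
For finite $N$, the function $R_N$ is bounded and continuous on $\Omega$ by \eqref{D.D2}.
By Lemma~\ref{lem:psi1}, the integral $R_\infty(q_\infty)$ converges absolutely almost
surely, and
\begin{equation}\label{R.tail}
\|R_N(q_N)-R_{N_1}(q_N)\|_{\psi_1}\ls N_1^{-\delta},\qquad \kappa_0\le N_1\le N\le\infty,
\quad N_1<\infty .
\end{equation}
Choosing $N_1$ large in terms of $s$, we conclude that
\begin{equation}\label{R.exp}
\sup_{\kappa_0\le N\le\infty}\E\,e^{s|R_N(q_N)|}<\infty\qquad\text{for every } s>0 .
\end{equation}

We also need that the potential energy in the Gibbs measure disappears in the limit. Let
$\Lambda_N=N^{2-\beta}\log N$.

\begin{lemma}\label{lem:P}
As $N\to\infty$, the probability that $M(q_N)>\Lambda_N$ tends to zero and
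\begin{equation}\label{P.est}
\big\|\one_{\{M(q_N)\le\Lambda_N\}}N^{-4}P(q_N)\big\|_{\psi_1}\to0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{f.low} and $\beta\le\alpha$,
\[
\E M(q_N)\ls\sum_{|n|\le N}\langle n\rangle^{-2\beta}+\sum_n\frac1{N^{2\beta}+N^{-4}n^2}
\ls N^{2-\beta},
\]
and the first claim follows from Markov's inequality. Apply \eqref{SZ} to the dyadic
blocks of $q_N$. For the block at frequency $J$, the sum of the variances is at most
$C\min\{N^{2-\beta},N^4/J\}$. Summing over the blocks, we get
$\|\,\|q_N\|_{L^\infty}\|_{\psi_2}\ls N^{1-\beta/2}\log^2N$. Since
$|P(q)|\le2M(q)\|q\|_{L^\infty}^{2/d}$, the norm in \eqref{P.est} is at most
\[
CN^{-4+(2-\beta)(1+\frac1d)}\log^5N .
\]
The exponent of $N$ equals $-2\beta$ for $d=1$ and $-1-3\beta/2$ for $d=2$. It is negative
in both cases by \eqref{beta.def}.
\end{proof}

\subsection{Invariance}

For finite $N$ and $q\in\Omega\cap L^2$, we obtain from \eqref{cons.comb}, \eqref{f.def}
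and \eqref{RN.def} that
\begin{equation}
\begin{aligned}
F_N(q)&:=b\kappa_0^{2\alpha}M(q)+2\alpha b\int_{\kappa_0}^N
\Big(M(q)+\sum_{j=1}^ma_jD(j\kappa;q)\Big)\kappa^{2\alpha-1}\,\dd\kappa\\
&\phantom{:}=b\sum_nu_N(n)|\wh q(n)|^2+R_N(q).
\end{aligned}
\end{equation}
By Lemma~\ref{lem:chi} and the conservation of $M$, the function
$\chi\,e^{-(F_N-M)/d}$, extended by zero outside $\Omega$, is conserved by the flow in
$L^2$. It is also bounded on $\{M\le\Lambda_N\}$. Hence its product with the Gibbs measure
\eqref{Gibbs}, taken with $\tau=N^{-4}$ and $\Lambda=\Lambda_N$, is invariant by
Theorem~\ref{thm:Gibbs}.

The sequence $bu_N(n)-1$ is bounded and $\sum_n(1+N^{-4}n^2)^{-1}<\infty$. Comparing the
Gaussian densities of the individual Fourier modes, we find
\[
\exp\Big(-\frac1d\sum_n\big(bu_N(n)-1\big)|\wh q(n)|^2\Big)\dd\mu[1+N^{-4}n^2]
=C_N\,\dd\mu[f_N]
\]
with $0<C_N<\infty$. Consequently, the measure
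\begin{equation}
\dd\nu_N=W_N\,\dd\mu[f_N],\qquad
W_N=\chi\,\one_{\{M\le\Lambda_N\}}\,e^{-(R_N+N^{-4}P)/d},
\end{equation}
is invariant under $\Phi_t$.

Put $W_\infty=\chi\,e^{-R_\infty/d}$. For fixed $N_1$, the function
$\chi\,e^{-R_{N_1}/d}$ is bounded and continuous on $\cX$. Therefore \eqref{qN.conv},
\eqref{R.tail} and Lemma~\ref{lem:P} imply that $W_N(q_N)\to W_\infty(q_\infty)$ in
probability. By \eqref{R.exp} and \eqref{P.est}, the variables $W_N(q_N)$ with large $N$
are bounded in $L^2$, so the convergence holds in $L^1$. Thus, for every bounded
continuous $\varphi:\cX\to\R$,
\[
\int\varphi\,\dd\nu_N=\E\big[\varphi(q_N)W_N(q_N)\big]
\to\E\big[\varphi(q_\infty)W_\infty(q_\infty)\big]=\int\varphi\,W_\infty\,\dd\mu[f_\infty].
\]
The function $\varphi\circ\Phi_t$ is bounded and continuous too, so the measure
$W_\infty\,\dd\mu[f_\infty]$ is invariant.

The set $U=\{\chi>0\}$ is open and invariant. Dividing by the conserved function $\chi$ on
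$U$, we conclude that
\begin{equation}\label{nu.U}
\dd\nu_U=\one_U\,e^{-R_\infty/d}\,\dd\mu[f_\infty]
\end{equation}
is invariant. It is a finite measure by \eqref{R.exp}.

\subsection{Comparison with $\mu$}

By \eqref{omega.cond}, \eqref{f.asym} and $\alpha>-1/2$, the numbers
$\lambda_n=\omega(n)/f_\infty(n)-1>-1$ form a sequence in $\ell^2$. By Kakutani's theorem,
$\mu$ is equivalent to $\mu[f_\infty]$, with the density
\[
Q=\frac{\dd\mu}{\dd\mu[f_\infty]}=\prod_n(1+\lambda_n)\,e^{-\lambda_nf_\infty(n)|\wh q(n)|^2};
\]
for \eqref{KdV} the product runs over $n>0$. In particular, $\mu(\cX)=1$.

Fix $s\in\R$. If $|s\lambda_n|\le1/2$, then the $s$-th power of the $n$-th factor has
$\mu[f_\infty]$-expectation
\[
\frac{(1+\lambda_n)^s}{1+s\lambda_n}=1+\BigO(\lambda_n^2).
\]
The finitely many other factors are bounded above and away from zero on $U$, because $U$
is bounded in $H^{-\gamma}$. Hence $\int_UQ^s\,\dd\mu[f_\infty]<\infty$ for all $s\in\R$.
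Together with \eqref{R.exp}, this shows that $\dd\nu_U=\one_UG\,\dd\mu$, where
\begin{equation}\label{G.moments}
G=e^{-R_\infty/d}Q^{-1}>0,\qquad \int_UG^s\,\dd\mu<\infty\quad\text{for all } s\in\R .
\end{equation}

Let $S\subset U$ be a Borel set and let $s>1$. Then $\Phi_tS\subset U$. Using
\eqref{G.moments}, H\"older's inequality and the invariance of $\nu_U$, we get
\[
\mu(\Phi_tS)\le C_s\,\nu_U(\Phi_tS)^{1-\frac1s}=C_s\,\nu_U(S)^{1-\frac1s}
\le C_s'\,\mu(S)^{(1-\frac1s)^2},
\]
with constants independent of $t$. Taking $s$ large gives \eqref{quant} for $U$.

Finally, denote by $U_j$ the set $U$ constructed with $\kappa_0=j$. These sets cover
$\cX$ by Lemma~\ref{lem:chi}(iii), which completes the proof of (iii). The measure
\[
\sum_{j=1}^\infty\frac{2^{-j}}{1+\nu_{U_j}(\cX)}\,\nu_{U_j}
\]
is finite and invariant, and its density with respect to $\mu$ is positive almost
everywhere. Normalizing it, we obtain $\nu$ in (i). Claim (ii) follows, since
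$(\Phi_t)_*\mu$ is equivalent to $(\Phi_t)_*\nu=\nu$.
\qed

\end{document}
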